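# Arithmeticity of Siegel measures

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

This paper determines the origin of the algebraic relations that can hold among the directions in an $\mathrm{SL}(N,\mathbf R)$-invariant random subset of $\mathbf R^N$, $N\ge3$. All such relations turn out to be due to lattices over number fields.

Two earlier theorems set the problem. Let $G=\mathrm{SL}(N,\mathbf R)$, and let $B_R$ be the closed ball of radius $R$ about $0$. A *Siegel measure* is an ergodic $G$-invariant probability measure on the space of Borel measures $\nu$ on $\mathbf R^N$ with $\sup_R R^{-N}\nu(B_R)<\infty$.

THEOREM 0.1 (Veech [15, Theorems 0.12, 0.20]). *Under a Siegel measure the mean of $\nu$ is a finite multiple of Lebesgue measure. Almost surely $\nu$ is the sum of a fixed multiple of Lebesgue measure and a singular measure.*

Nothing is said there about the form of the singular part. In the plane it may come from a moduli space of quadratic differentials, or from any nonuniform Fuchsian lattice [15, §§12, 16]. In every dimension it may be a Poisson process, a random lattice, or a random set of the following kind.

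Let $K\subset\mathbf R$ be a number field, $n\ge N$, and $L\subset K^n$ an $\mathcal O_K$-lattice. Write $(K\otimes_{\mathbf Q}\mathbf R)^n=\mathbf R^N\times W$, where $\mathbf R^N$ consists of the first $N$ coordinates at the given real place. For $h\in \mathrm{GL}_n(K\otimes\mathbf R)$ and $r>0$ we call

$$(0.2)\qquad M=\{x\in\mathbf R^N\mid (x,w)\in hL\text{ for some }|w|\le r\}$$

an *arithmetic cut-and-project set*. By Ratner's theorem [13], an ergodic $G$-invariant law for $hL$ is homogeneous. Marklof and Strömbergsson [12] introduced random sets of this type, and they have been classified.

THEOREM 0.3 (Rühr–Smilansky–Weiss [14, Theorem 1.1]). *For $N\ge3$, an ergodic $G$-invariant law on irreducible cut-and-project sets comes from a closed orbit of an algebraic group whose Levi subgroup is the restriction of scalars of $\mathrm{SL}_n$ from a real number field.*

Theorem 0.3 assumes that a lattice is present. Our main theorem produces the lattice from invariance and a single polynomial relation. The *slopes* of the line through $0$ and $x$ are the numbers $x_1/x_N,\dots,x_{N-1}/x_N$.

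THEOREM 0.4. *Let $N\ge3$, and let $\nu$ be distributed according to a Siegel measure. There is a countable, possibly empty, family of random arithmetic cut-and-project sets $M_j$ such that the joint law of $(\nu,M_1,M_2,\dots)$ is $G$-invariant and the following hold almost surely.*

I. *The singular part of $\nu$ is carried by the countable set $\mathcal L$ of lines through $0$ which have positive mass.*

II. *Let $\mathcal L_a$ be the set of lines of $\mathcal L$ which contain a nonzero point of some $M_j$. The slopes of the lines of $\mathcal L\setminus\mathcal L_a$ are algebraically independent over the field generated by the slopes of the lines of $\mathcal L_a$.*

The joint invariance is essential to the statement. It forces the lines which $M_j$ shares with $\nu$, if there are any, to account for a subset of $M_j$ of positive intensity.

COROLLARY 0.5. (a) *If the slopes of $\mathcal L$ generate a field of finite transcendence degree, then $\mathcal L=\mathcal L_a$.*

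(b) *Fix a nonzero polynomial with real coefficients. Almost surely, every tuple of distinct lines of $\mathcal L$ whose slopes annihilate it contains a line of $\mathcal L_a$. This applies, for example, to $N$ lines in a hyperplane.*

The planar examples above satisfy the hypothesis of (a), since their coordinates lie in a field generated by finitely many periods or matrix entries. Thus the construction from quadratic differentials has no nonarithmetic counterpart in higher dimensions.

Marklof has asked for a classification of the random sets which are invariant under translations as well [1, Problem 2.8.1]. Frączyk and Machado [8] solved a discrete analogue. They conjectured that such a point process is Poisson or else meets an invariant cut-and-project set. We obtain the following alternative.

COROLLARY 0.6. *Let $N\ge3$, and let $\Lambda$ be a point process of finite intensity which is invariant and ergodic under $G\ltimes\mathbf R^N$. Either the coordinates of all its points are almost surely algebraically independent, or a subset of $\Lambda$ of positive intensity lies in $\mathbf RM$, where $M$ is an arithmetic cut-and-project set and $(\Lambda,M)$ has a $G$-invariant law.*

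Lines, rather than points, are the natural objects here, because points can be moved radially at random without destroying $G$-invariance. Marklof's Farey process [11] is an instructive example. It is the central projection of a slab in a random lattice of $\mathbf R^{N+1}$. Its lines are arithmetic, although it is mixing under translations and so has no Bragg peaks off the origin.

We do not prove that $\mathcal L\setminus\mathcal L_a$ comes from a Poisson process, and we do not determine which subsets of the $M_j$ occur.

The proof follows the plan of Margulis' arithmeticity theorem: infinitesimal rigidity gives algebraicity, and superrigidity at the other places gives integrality. There is no discrete group to start from. Its place is taken by the space $T$ of vector fields on the random set which are induced by derivations of the field $\mathbf R$.

Section 2 shows that one algebraic relation makes $T$ finite dimensional on a subset of positive intensity. This adapts the rank bounds for design matrices of [2], [4], [5]. Section 3 proves that the cocycle on any such space is integrable. That allows us, in Section 4, to apply Zimmer's cocycle superrigidity theorem [16] in the form given by Fisher and Margulis [6]. Section 5 lifts the random set to a projectively algebraic configuration in a space of possibly higher dimension. Section 6 constructs the lattice, and Section 7 completes the proofs.

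## 1. Preliminaries

Throughout, $N\ge3$ and $d=N-1$. The group $G$ acts ergodically on a standard probability space $(X,\mathbf P)$, preserving $\mathbf P$. Equivariant objects depend measurably on $\omega\in X$. They are modified on null sets so as to be exactly equivariant on an invariant conull set [16, Appendix B]. By the Howe–Moore theorem, noncompact closed subgroups of $G$ are ergodic on $X$.

We call $x_N$ the *height* of $x$, and write $z(x)\in\mathbf R^d$ for its vector of slopes. The subgroup $A\cong\mathrm{SL}(d,\mathbf R)\ltimes\mathbf R^d$ which preserves heights acts on slopes by affine maps. Its translations are written $u_w$, $w\in\mathbf R^d$. The stabilizer of $e_1$ in $G$ is written $H$.

*Definition* 1.1. A *process* is an equivariant set $\Lambda=\Lambda_\omega\subset\mathbf R^N\setminus\{0\}$, of finite positive intensity, with at most one point on each line through $0$. A *subprocess* is a nonempty equivariant subset of $\Lambda$, defined over $X$ or over a finite ergodic extension of $X$.

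A nonempty equivariant set of nonzero vectors is infinite, since $G$ preserves no probability measure on $\mathbf R^N\setminus\{0\}$. Almost surely no point of a process has a zero coordinate.

The invariant measure $\int\sum_{x\in\Lambda_\omega}\delta_{(\omega,x)}\,\mathbf P(d\omega)$ disintegrates over $x$. Its normalized fibre over $e_1$ is the *Palm measure*, which is $H$-invariant. An invariant statement holds almost surely at all points of $\Lambda$ exactly when it holds at $e_1$ for Palm almost every $\omega$.

LEMMA 1.2. *Let $G$ or $H$ act algebraically on a finite dimensional vector space $V$, commuting with a compact group $C$. If a random vector or subspace of $V$ has a law which is invariant modulo $C$, then it is almost surely fixed.*

*Proof.* Average over $C$ to make the law invariant. Both groups are generated by unipotent one-parameter subgroups. For such a subgroup, a recurrent point of $V$ or of a Grassmannian is fixed. Apply Poincaré recurrence. □

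The next proof uses the truncation argument of [15, Corollary 2.8]. Related statements for stationary processes of flats are in [10].

PROPOSITION 1.3. *Let $\nu$ be an equivariant measure on $\mathbf R^N\setminus\{0\}$ with mean $c\,dx$, $c<\infty$. On linearly independent pairs the mean of $\nu\times\nu$ is $c'\,dx\,dy$, with $c'\le c^2$.*

*Proof.* Assume $c>0$. Restrict $\nu$ to heights in $[1,2]$, and let $\kappa$ be its image under $z$. This is an ergodic stationary random measure on $\mathbf R^d$ of intensity $m=c\int_1^2t^d\,dt$. Its Palm distribution, with expectation $\mathbf E^0$, is $\mathrm{SL}(d,\mathbf R)$-invariant.

Let $S=\{0<z_1\le1,\ 0\le z_j/z_1<1\ (j>1)\}$, and let $\lambda=k^{d-1}$ with $k\in\mathbf N$. Divide the range of the ratios $z_j/z_1$ into cubes of side $k^{-d}$. This partitions $\lambda S$ into $\lambda^d$ images of $S$ under $\mathrm{SL}(d,\mathbf R)$. By concavity, for every $t>0$,

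$$\mathbf E^0\min(\kappa(S),t)\le \mathbf E^0\min(\lambda^{-d}\kappa(\lambda S),t).$$

By Wiener's ergodic theorem, almost surely $\limsup\lambda^{-d}\kappa(z+\lambda S)\le m|S|$ for all $z$ simultaneously. This therefore holds under the Palm distribution too. Letting $\lambda$ and then $t$ tend to infinity gives $\mathbf E^0\kappa(S)\le m|S|$.

Thus the Palm intensity off $0$ is $m'\,dz$ with $m'\le m$, and the mean of $\kappa\times\kappa$ off the diagonal is $mm'\,dz\,dz'$. Since $G$ is transitive on independent pairs, the proposition follows. □

Apply this to the part of $\nu$ which charges no line through $0$. Its mass on any bounded set has variance zero, so it is a multiple of Lebesgue measure. With Theorem 0.1 this proves Part I of Theorem 0.4. For a process of intensity $c$ we also obtain

$$(1.4)\qquad \operatorname{Var}\operatorname{Card}(\Lambda\cap S)\le c|S|\qquad(S\text{ bounded and Borel}).$$

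## 2. A rank bound

The first lemma is a form of the radial isotropy theorem of Barthe [3] and Forster [7].

LEMMA 2.1. *Let $F_1,\dots,F_n$ be subspaces of a finite dimensional real vector space. Suppose $\sum_i\dim(F_i\cap W)\le s\dim W$ for every subspace $W$, where $s>0$. For some inner product, the orthogonal projections $P_i$ onto the $F_i$ satisfy $\sum_iP_i\le2s$.*

*Proof.* Fix a Euclidean structure. On quadratic forms $0<Q\le I$ consider

$$\Phi(Q)=\sum_i\log\det(Q|_{F_i})-2s\log\det Q.$$

We claim $\Phi\to\infty$ as $\det Q\to0$. It suffices to consider sequences whose eigenbases converge to a basis $(f_j)$, the eigenvalues being ordered as $\lambda_1\le\lambda_2\le\dots\le1$.

Let $W_j=\operatorname{span}(f_1,\dots,f_j)$, and let $J_i$ be the set of $j$ at which $\dim(F_i\cap W_j)$ jumps. The coordinates in $J_i$ are independent on $F_i$. By the Cauchy–Binet formula, $\det(Q|_{F_i})\ge c\prod_{j\in J_i}\lambda_j$ far out in the sequence. Since $\sum_i\operatorname{Card}(J_i\cap[1,j])\le sj$, summation by parts gives $\Phi(Q)\ge-s\log\det Q-O(1)$. This proves the claim.

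Take as inner product a form $Q$ which minimizes $\Phi$. For a $Q$-unit vector $v$, the derivative of $\Phi(Q-tQ(\cdot,v)^2)$ at $t=0^+$ is $2s-\sum_i|P_iv|^2$. It must be nonnegative. □

LEMMA 2.2. *Given $k,a,b>0$ there are $m,c>0$ with the following property. Let $F_x$, $x\in S$, be at most $n$ subspaces of a real vector space, each of dimension at most $N$. Let $\theta$ be a measure of mass at least $a$ on tuples $(y_0,\dots,y_k)$ of distinct elements of $S$ with $F_{y_0}\subset F_{y_1}+\dots+F_{y_k}$. Assume*

$$\theta\{y_i=x,\ y_j=x'\}\le bn^{-2}\qquad(i\ne j;\ x,x'\in S).$$

*Then some subspace of dimension at most $m$ contains $F_{y_0}$ for at least $cn$ distinct first entries $y_0$.*

*Proof.* Start with $W=0$. Suppose the tuples with $F_{y_0}\not\subset W$ have mass at least $a/2$. Work modulo $W$. Let $s$ be the least constant for which the images $\bar F_x$ satisfy the hypothesis of Lemma 2.1, and use the resulting inner product.

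Each of these tuples gives vectors $v_i\in\bar F_{y_i}$, not all zero, with sum zero. If $v_i$ is the longest, then $|\langle v_i,v_j\rangle|\ge|v_i|^2/k$ for some $j\ne i$. Hence $\operatorname{tr}P_{y_i}P_{y_j}\ge k^{-2}$. Integration against $\theta$ gives

$$\frac a{2k^2}\le(k+1)^2\frac b{n^2}\operatorname{tr}\Big(\sum_xP_x\Big)^2\le(k+1)^2\frac b{n^2}\cdot2sNn.$$

So $s\ge c_1n$, with $c_1>0$ depending only on $k,a,b,N$. By the definition of $s$, we can enlarge $W$ so that $\sum_x\dim(F_x\cap W)$ increases by at least $c_1n$ times the increase of $\dim W$.

That sum never exceeds $Nn$, so the procedure stops with $\dim W\le N/c_1$. Then $F_{y_0}\subset W$ on a set of tuples of mass at least $a/2$. Each value of $y_0$ has mass at most $b/n$, and the lemma follows. □

An *arrangement* on a process assigns to the points $x\in\Lambda_\omega$ subspaces $F_x$, of dimension at most $N$, of a real vector space depending on $\omega$. The *rank* of a subset of $\Lambda_\omega$ is the dimension of the sum of its $F_x$. We require ranks of finite subsets to be measurable and $G$-invariant. A point $x$ is *dependent* if $F_x\subset\sum_{y\ne x}F_y$.

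THEOREM 2.3. *Every subprocess $\Lambda_1$ consisting of dependent points contains a subprocess of finite rank.*

*Proof. Step* 1: *large finite sets of bounded rank.* By Proposition 1.3, distinct points have distinct first slopes. We can therefore choose $k$, $\rho$, a compact set $I\subset\mathbf R\setminus\{0\}$, and, for $\omega$ in a set $\Omega$ of positive probability, a tuple $\tau(\omega)=(y_0,\dots,y_k)$ such that:

- $y_0\in\Lambda_1$ and $F_{y_0}\subset F_{y_1}+\dots+F_{y_k}$;
- the heights lie in $I$, and $|z(y_i)|\le\rho$;
- the first slopes differ pairwise by at least $1/\rho$.

Let $a_R=\operatorname{diag}(R,R^{-1/(d-1)},\dots,R^{-1/(d-1)})\in\mathrm{SL}(d,\mathbf R)$. Let $g\in A$ be the random map $z\mapsto qa_Rz+w$, with $q$ uniform in $\mathrm{SO}(d)$ and $w$ uniform in the ball of radius $R$. For fixed $\omega$, let $\theta$ be the distribution of $g\tau(g^{-1}\omega)$ on the event $g^{-1}\omega\in\Omega$. The mass of $\theta$ is at most $1$ and has mean $\mathbf P(\Omega)$. Its tuples have heights in $I$ and slopes of norm at most $CR$. The expected number of such points of $\Lambda$ is $O(R^d)$.

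Two points with slopes $z,z'$ can belong to the same tuple only if

$$|z-z'|\ge R/\rho,\qquad z-z'\in qa_RB_{2\rho},\qquad w\in z-qa_RB_\rho,$$

the balls being those of $\mathbf R^d$. Given the first condition, the second confines $qe_1$ to two caps of radius $O(R^{-d/(d-1)})$, and so has probability $O(R^{-d})$. Given $q$, the third also has probability $O(R^{-d})$.

Lemma 2.2 therefore applies with $n$ a constant multiple of $R^d$, with probability bounded below. We obtain measurable sets $Z_R(\omega)\subset\Lambda_1$, with heights in $I$ and slopes of norm at most $CR$, such that

$$\operatorname{rank}Z_R\le m,\qquad \mathbf E\operatorname{Card}Z_R\ge cR^d.$$

*Step* 2: *invariance under $A$.* Call a sequence of points *ascending* if each term increases the rank of the preceding ones. At most $m$ terms of an ascending sequence lie in $Z_R$. Set

$$p_R(\omega,x)=|B_{2CR}|^{-1}\int_{\mathbf R^d}\mathbf 1\{u_wx\in Z_R(u_w\omega)\}\,dw\in[0,1].$$

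This function is invariant under the $u_w$. So it is a function on the Palm space of the stationary process of points of $\Lambda_1$ with height in $I$. Its mean there is at least a constant $c_2>0$. For every ascending sequence $(y_i)$ of such points whose slopes have diameter at most $CR$, the function $p=p_R$ satisfies

$$(2.4)\qquad\sum_ip(\omega,y_i)\le m.$$

By Mazur's lemma, a weak $L^2$ limit of the $p_R$ satisfies (2.4) with no restriction on the diameter. The functions $0\le p\le1$ with mean at least $c_2$ and this property form a closed convex set, invariant under $\mathrm{SL}(d,\mathbf R)$. Its element $p$ of least norm is therefore $A$-invariant.

The set $\{p\ge c_2/2\}$ has positive intensity, and by (2.4) it has finite rank. Let $Z(\omega)$ consist of all $x\in\Lambda_1$ such that $F_x$ lies in its span. Then $Z$ is $A$-equivariant, nonempty and of finite rank, and it is determined by a finite subset of $\Lambda_\omega$.

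*Step* 3: *invariance under $G$.* Since $A$ is the stabilizer of the height functional $\ell_0$, we may define $Z(\omega,g\ell_0)=gZ(g^{-1}\omega)$. For fixed $\omega$ this is a measurable function of the covector $\ell=g\ell_0$ with countably many values.

By the Lebesgue density theorem, the proportion of pairs $\ell,\ell'$ in a fixed ball, at distance less than $\epsilon$, with $Z(\omega,\ell)\ne Z(\omega,\ell')$ tends to $0$ with $\epsilon$. But $\mathbf P\{Z(\omega,\ell)\ne Z(\omega,\ell')\}$ is the same for all independent pairs, since $G$ is transitive on them. Hence it is zero. The almost constant value of $Z(\omega,\cdot)$ is the required subprocess. □

## 3. Integrability

A *scalar family* on a process $\Lambda$ is an equivariant finite dimensional space of real, or of complex, functions on $\Lambda$. A *vector family* is an equivariant finite dimensional space of functions $f$ with $f(x)\in\mathbf R^N/\mathbf Rx$. The actions are $(gf)(gx)=f(x)$ and $(gf)(gx)=gf(x)$, respectively.

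A measurable choice of bases turns a family into a linear cocycle. We need bases for which this cocycle is integrable. Fix a nonzero family. Write $[f]_{R,m}$ for the $\lceil m\rceil$-th largest of the Euclidean norms $|f(x)|$, $x\in\Lambda\cap B_R$, or $0$ if there are too few points.

LEMMA 3.1. *For every $J>1$ there are $\epsilon,\beta,\gamma>0$ such that, outside an event of probability $O(R^{-\gamma})$, every nonzero $f$ in the family satisfies*

$$(3.2)\qquad[f]_{R,\,\epsilon R^N}\le R^\beta\,[f]_{R/16,\,J\epsilon R^N},$$

*and the right side is positive.*

*Proof. Step* 1: *good windows.* Call a subset of $\Lambda$ *determining* if no nonzero $f$ vanishes on it. Let $\Omega$ be the event that $\Lambda\cap B_{2\rho}$ is determining and that, for every $f$ and every line $\ell$ through $0$, at least $c_0\rho^N$ points $x\in\Lambda\cap B_{\rho/16}$ satisfy

$$\operatorname{dist}(x,\ell)\ge c_0\rho,\qquad |f(x)|\ge C_0^{-1}\max_{\Lambda\cap B_{2\rho}}|f|.$$

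This event is rotation invariant. We claim that, for some fixed $c_0>0$, its probability is arbitrarily close to $1$ when $\rho$ and then $C_0$ are large.

Choose a compact set $S$ missing the hyperplane $x_N=0$ such that $\Lambda\cap S$ is determining with positive probability. Let $S_1=\{\eta\le|x_N|\le1/32,\ |z|\le1/10\}$, with $\eta$ small and fixed. The image of $\rho S_1$ under a suitable diagonal element of $G$ contains $\asymp\rho^N$ disjoint translates $u_wS$, with $w$ running over the points of a fixed lattice in a large ball. By the ergodic theorem, with probability tending to $1$, the set $\Lambda\cap\rho S_1$ contains $c_0\rho^N$ disjoint determining subsets.

The same holds for the set $S_2$ obtained by rotating the axis of $S_1$ through a right angle. Every line through $0$ stays a definite distance from $S_1$ or from $S_2$. The maximum of $|f|$ on a determining set is a norm, and the claim follows.

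Below, $\epsilon$ is chosen small in terms of $J$. Then $\rho\ge\epsilon^{-1/(2N)}$ and $C_0$ are chosen so that $\mathbf P(\Omega)\ge1-\epsilon$, and finally $R$ is large. The constants $c_i,C$ do not depend on $\epsilon,\rho,R$.

Put $a=\operatorname{diag}(R/\rho,\dots,R/\rho,(\rho/R)^d)$. For $q\in\mathrm{SO}(N)$ call $qaB_{2\rho}$ a *window*, and call it *good* if $(qa)^{-1}\omega\in\Omega$. Matrix coefficients of rotation invariant functions of mean zero decay like a power of $\|a\|$ [9, Chapter V]. So, outside an event of probability $O(R^{-\gamma})$, the proportion of windows which are not good is at most $2\epsilon$.

*Step* 2: *spacing of directions.* Let $\phi(x,y)$ be the sine of the angle between $x$ and $y$. Outside an event of probability $O(R^{-1/4})$ the following hold for the points of $\Lambda\cap B_R$.

- For every $x$ and every $t\ge R^{-1/2}$, at most $Ct^dR^N$ points $y$ have $\phi(x,y)\le t$.
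- The sum of $1/\phi(x,y)$ over distinct pairs with $\phi(x,y)<R^{-1/2}$ is at most $R^{2N-1/4}$.

The first follows from (1.4) and Chebyshev's inequality, applied to $O(R^{d/2})$ cones of aperture $R^{-1/2}$. The second follows from Markov's inequality, since by Proposition 1.3 the sum has mean $O(R^{2N-1/2})$.

Split at $\phi=\sqrt\epsilon$ and sum dyadically below this value. For every $Z\subset\Lambda\cap B_R$ with $\lceil\epsilon R^N\rceil$ points we get

$$(3.3)\qquad\sum_{x\ne y\in Z}\phi(x,y)^{-1}\le C\epsilon^{3/2}R^{2N}.$$

*Step* 3: *propagation.* Let $t>0$ be the left side of (3.2), and take $Z$ as above with $|f|\ge t$ on $Z$. Put $w=(\rho/R)^N$. A point $x\in B_R$ lies in the window if $|\langle qe_N,x\rangle|\le w|x|$. For uniform $q$ this has probability $\asymp w$. It holds for two points with probability $O(w^2/\phi(x,y))$. By (3.3) and the second moment inequality, the proportion of windows meeting $Z$ is at least

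$$c_1\frac{(\rho^N\epsilon)^2}{\rho^N\epsilon+\rho^{2N}\epsilon^{3/2}}\ge c_2\sqrt\epsilon.$$

For small $\epsilon$, at least half this proportion consists of good windows.

In a good window meeting $Z$, apply the definition of $\Omega$ to $(qa)^{-1}f$ and the line $\mathbf Re_N$. This yields $c_0\rho^N$ points $x$ of the window with

$$c_0R\le|x|\le R/16,\qquad |f(x)|\ge tR^{-\beta},$$

where $\beta$ depends only on $N$. Any one point with $|x|\ge c_0R$ lies in a proportion $O(w)$ of the windows. There are consequently at least $c_3\sqrt\epsilon R^N$ such points in all. This exceeds $J\epsilon R^N$ when $\epsilon$ is small, proving (3.2).

The same count, made over all good windows, shows that a nonzero $f$ is nonzero at more than $J\epsilon R^N$ points of $B_{R/16}$. □

PROPOSITION 3.4. *Every family has measurable bases in which its cocycle $\alpha$ satisfies $\sup_{g\in S}\log^+\|\alpha(g,\cdot)^{\pm1}\|\in L^1(\mathbf P)$ for all compact $S\subset G$.*

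*Proof.* Apply Lemma 3.1 with $J$ larger than $2^N$ and than one plus the real dimension of the family. Put $q_R(f)=[f]_{R/2,\,\epsilon R^N}$. Call $R$ *regular* for $\omega$ if, for all $f\ne0$,

$$q_R(f)\le4R^\beta[f]_{R/8,\,J\epsilon R^N}\ne0.$$

Let $U=\{g\mid\|g^{\pm1}\|\le2\}$. If Lemma 3.1 holds at $(\omega,R)$, then $R$ is regular for $g\omega$ for all $g\in U$. Let $r(\omega)\geq 2$ be the least power of two from which on all powers of two are regular. Then $r^*(\omega)=\sup_{g\in U}r(g\omega)$ has a polynomially decaying tail.

Regularity, together with the monotonicity of $[f]_{R,m}$ in $R$ and $m$, gives three comparisons.

- If $R$ and $2R$ are regular, then $q_R$ and $q_{2R}$ agree within a factor $4(2R)^\beta$.
- If $g\in U$ and $R$ is regular for $g\omega$, then $q_R(gf)\le8R^\beta q_R(f)$.
- If $R$ is regular and $j\le J$, then $q_R(f_1+\dots+f_j)\le4R^\beta\sum_iq_R(f_i)$.

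Define $\|f\|_\omega=\inf\sum_iq_{r(\omega)}(f_i)$, the infimum being over finite decompositions $f=\sum f_i$. By Carathéodory's theorem $J$ terms suffice. The third comparison shows that this is a norm, equal to $q_{r(\omega)}$ within a factor $4r(\omega)^\beta$.

The first two comparisons now give

$$\sup_{g\in U}\ \sup_{f\ne0}\Big|\log\frac{\|gf\|_{g\omega}}{\|f\|_\omega}\Big|=O(\log^2r^*(\omega)),$$

which is integrable. Choose bases orthonormal for the John ellipsoids of these norms. Any compact set is covered by finitely many translates $Ug_i$, and the cocycle identity finishes the proof. □

## 4. Polynomial structure

We use the following facts about measurable cocycles on $G\times X$. Call a linear cocycle *standard* if it is cohomologous to $\pi(g)c(g,\omega)$, where $\pi$ is a representation of $G$ and $c$ takes values in a compact group commuting with $\pi$.

(C1) A real or complex linear cocycle with the integrability property of Proposition 3.4 is standard [6, Theorem 1.3].

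(C2) A cocycle into an amenable locally compact group is cohomologous to one into a compact subgroup [16, Theorem 9.1.1].

(C3) Over a finite extension of $X$, and with no integrability hypothesis, a real or complex linear cocycle with reductive algebraic hull is standard. Over such an extension, a $p$-adic linear cocycle is cohomologous to one into a compact group. These statements follow from Zimmer's theorem [16, Theorem 5.2.5], applied to the adjoint semisimple quotient of the hull, and from (C2).

(C4) A cocycle into a countable group $\Gamma$ is cohomologous to one into a finitely generated subgroup.

To recall the proof of (C4), exhaust $\Gamma$ by finitely generated subgroups $\Gamma_j$. For large $j$ the indicator of the trivial coset is almost invariant in $L^2(X,\ell^2(\Gamma/\Gamma_j))$. By property (T) it is close to an invariant vector. The largest entry of that vector defines an equivariant map to $\Gamma/\Gamma_j$.

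Let $\mathcal P_k$ be the space of homogeneous polynomials of degree $k$ on $\mathbf R^N$. A scalar family is *isometric* if it has a $G$-invariant measurable inner product. We write $x_j$ also for the $j$-th coordinate function on $\Lambda$.

THEOREM 4.1. *Every scalar family has the form $\sum_k\mathcal P_k\cdot C_k$, with finitely many isometric families $C_k$. Every vector family is the image modulo $\mathbf Rx$ of $\sum_k(\mathcal P_k\cdot C_k)\otimes\mathbf R^N$, with such $C_k$. For an isometric family $C$, multiplication embeds $\mathbf R[x_1,\dots,x_N]\otimes C$ in the functions on $\Lambda$.*

*Proof.* By Proposition 3.4 and (C1), the family is $\bigoplus_VV\otimes C_V$. Here $V$ runs over irreducible representations of $G$, and a compact cocycle acts on $C_V$. Under the Palm measure, evaluation at $e_1$ is a random linear map whose law is $H$-invariant modulo the compact group. By Lemma 1.2 it is an $H$-map on each copy of $V$.

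The unipotent radical of $H$ acts trivially on the scalars and on $\mathbf R^N/\mathbf Re_1$. The coinvariants of $V$ under this radical form an irreducible $\mathrm{SL}(d,\mathbf R)$-module. A nonzero $H$-map therefore prescribes all but one of the labels of the lowest weight of $V$, and it is unique up to a scalar.

As the remaining label runs over $k\ge0$, we obtain $V=\mathcal P_k$ in the scalar case. In the vector case we obtain $V=(\mathcal P_k\otimes\mathbf R^N)/(\mathcal P_{k-1}\cdot x)$. In both cases the $H$-map is evaluation at $e_1$. By equivariance, $p\otimes c$ takes at $x$ the value $c(x)p(x)$, where the scalar $c(x)$ depends linearly on $c$. This proves the first two assertions.

In bounded degree, the kernel of the multiplication map is an equivariant subspace of a standard cocycle. By Lemma 1.2 it is stable under the action of $G$ on the polynomial factor. Hence it is a sum of spaces $\mathcal P_k\otimes C'_k$, and plainly each $C'_k$ is zero. □

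COROLLARY 4.2. *Let $E$ be a scalar family, $\psi$ a function on $\Lambda$, and $i\ne j$.*

(a) *If $x_i\psi,\ x_j\psi\in E$, then $x_l\psi\in E$ for all $l$.*

(b) *If $x_i\psi,\ x_j\psi\in x_iE+x_jE$, then $\psi\in E$.*

*Proof.* The family $C=\sum C_k$ is isometric, being a quotient of $\bigoplus C_k$. So identities among functions in $\mathbf R[x]\cdot C$ are formal polynomial identities.

In (a), the identity $x_j(x_i\psi)=x_i(x_j\psi)$ shows that $x_i\psi$ is formally divisible by $x_i$. Thus $\psi\in\sum_k\mathcal P_{k-1}C_k$.

In (b), write $x_i\psi=x_ia+x_jb$ and $x_j\psi=x_ja'+x_ib'$, with $a,b,a',b'\in E$. Then $x_ix_j(a-a')=x_i^2b'-x_j^2b$. So $b=x_ib''$ with $b''\in\sum_k\mathcal P_{k-1}C_k$, and $\psi=a+x_jb''\in E$. □

## 5. Derivations

Let $\mathcal D$ be the real vector space of derivations $\mathbf R\to\mathbf R$. It is closed under commutators. Real numbers $t_1,\dots,t_m$ are algebraically independent exactly when the functionals $D\mapsto Dt_i$ are linearly independent. Derivations act on vectors coordinatewise and on functions pointwise.

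For a process $\Lambda$, let $T$ be the space of all vector fields

$$x\longmapsto Dx+Yx \pmod{\mathbf Rx}\qquad(D\in\mathcal D,\ Y\in\mathfrak{sl}_N(\mathbf R)).$$

It is equivariant, since $D(gx)=gDx+(Dg)x$.

Almost surely the term $Yx$ may be omitted. Indeed, fix $\omega$. Haar almost every $g$ is a generic point of $\mathrm{SL}_N$ over the countable field generated by the coordinates of $\Lambda_\omega$. For every $Y$ there is then a derivation which vanishes on this field and satisfies $Dg=Yg$. This proves the assertion at $g\omega$, and Fubini's theorem applies.

Evaluation at $x$ embeds the annihilator $x^\perp$ in the dual of $T$. Call the image $F_x$. This is an arrangement, and almost surely the rank of a set is the transcendence degree of its slopes. Measurability follows because there are only countably many varieties over $\mathbf Q$.

The intersection of $F_x$ with $\sum_{y\ne x}F_y$ is an equivariant subspace of $x^\perp$. Since $H$ is irreducible on $e_1^\perp$, Lemma 1.2 shows that it is zero or everything. Thus we have the following alternative.

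(5.1) *Each point is either dependent, or its slopes are algebraically independent over the field generated by the slopes of all the other points.*

For the rest of this section and in Section 6, $\Lambda$ has finite rank, so that $T$ is a vector family. We replace $\Lambda$ by a subprocess of least rank. Then no nonzero element of $T$ vanishes on a subprocess.

Let $E$ be the space of real functions $\varphi$ on $\Lambda$ with $\varphi v\in T$ for all $v\in\mathbf R^N$. It is a scalar family containing the $x_j$. By Theorem 4.1,

$$(5.2)\qquad T=E\otimes\mathbf R^N\pmod{\mathbf Rx}.$$

LEMMA 5.3. *For every $D\in\mathcal D$ there is a function $\rho$ on $\Lambda$ such that $(D-\rho)E\subset E$.*

*Proof.* Suppose first that $D$ annihilates $z=x_i/x_j$ at every point, for some $i\ne j$. By (5.2),

$$\mathcal S:=\{D'z\mid D'\in\mathcal D\}=x_j^{-2}(x_iE+x_jE).$$

Since $D(D'z)=[D,D']z$, we have $D\mathcal S\subset\mathcal S$. Corollary 4.2(b) says that

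$$x_j^{-1}E=\{\psi\mid\psi\in\mathcal S,\ z\psi\in\mathcal S\}.$$

So $D$ preserves $x_j^{-1}E$, and we may take $\rho=Dx_j/x_j$.

In general, write $Dx\equiv\sum_l\varphi_le_l$ modulo $\mathbf Rx$, with $\varphi_l\in E$. By (5.2) there are derivations $D_l$ with $D_lx\equiv\varphi_le_l$. Because $N\ge3$, each $D_l$ annihilates some ratio $x_i/x_j$. The remainder $D-\sum_lD_l$ annihilates all the ratios. Add the corresponding functions $\rho$. □

Let $n=\dim E$, and lift each $x\in\Lambda$ to the evaluation functional $\tilde x\in E^*$. There is an equivariant linear map $\xi:E^*\to\mathbf R^N$ with $\xi\tilde x=x$.

By minimality, the lifts of every subprocess span $E^*$. They are also *connected*: they do not lie in the union of two complementary proper subspaces. Otherwise a part of the finest such decomposition would give a subprocess, over a finite extension, on which a nonzero element of $E$ vanishes.

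Fix a subprocess $\Lambda'$. Choose a basis $\tilde b_1,\dots,\tilde b_n$ among its lifts, with dual basis $\varphi_i$. Join the index $i$ to the point $x\in\Lambda'$ when $\varphi_i(x)\ne0$. The resulting bipartite graph is connected. A cycle in it defines a *cycle product*

$$\frac{\varphi_{i_1}(y_1)}{\varphi_{i_2}(y_1)}\,\frac{\varphi_{i_2}(y_2)}{\varphi_{i_3}(y_2)}\cdots\frac{\varphi_{i_m}(y_m)}{\varphi_{i_1}(y_m)}.$$

These products are unchanged by linear isomorphisms and by rescaling the individual lifts. After rescaling along a spanning tree, every nonzero coordinate is $1$ or a cycle product.

Hence the field $K(\Lambda')$ generated by the cycle products is the least field $K$ with the following property: in some basis of $E^*$, all lifts of $\Lambda'$ are proportional to vectors of $K^n$. By connectedness, for any real field $K\supset K(\Lambda')$ these bases form a single orbit of $\mathbf R^*\cdot\mathrm{GL}_n(K)$.

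PROPOSITION 5.4. *The field $K(\Lambda')$ is algebraic over $\mathbf Q$ and almost surely constant.*

*Proof.* Take $D$ and $\rho$ as in Lemma 5.3. Evaluating $(D-\rho)\varphi_i\in E$ at the $b_j$ shows that it equals $-\rho(b_i)\varphi_i$. Thus

$$D\varphi_i(x)=(\rho(x)-\rho(b_i))\varphi_i(x).$$

It follows that every derivation annihilates every cycle product, so these products are algebraic. The field is a $G$-invariant function of $\omega$ with values in the subsets of a fixed countable set. It is constant by ergodicity. □

## 6. Construction of the lattice

THEOREM 6.1. *Let $\Lambda$ be a process whose slopes have finite transcendence degree. Over a finite extension of $X$ there is an equivariant arithmetic cut-and-project set $M$ such that $\mathbf RM$ contains a subprocess of $\Lambda$.*

*Proof.* We keep the notation of Section 5. Passing to a subprocess and restricting $E$ preserves (5.2), spanning and connectedness. We do this freely.

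*Step* 1: *the field.* Let $F$ be the field of real algebraic numbers. By Proposition 5.4, the projectivized cocycle on $E^*$ takes values in $\mathrm{PGL}_n(F)$. By (C4) it reduces to $\mathrm{PGL}_n(K_0)$, for a number field $K_0\subset F$.

The field of definition over $K_0$ of the line $\mathbf R\tilde x$ is an invariant of the point $x$, with countably many possible values. Fixing one value gives a subprocess $\Lambda'$ for which $K(\Lambda')$ is a number field. Replace $\Lambda$ by a subprocess for which this field $K$ has least degree. Then

$$(6.2)\qquad K(\Lambda')=K\quad\text{for every subprocess }\Lambda'.$$

*Step* 2: *the integral structure.* The cocycle on $E^*$ now takes values in $\mathbf R^*\cdot\mathrm{GL}_n(K)$, a Lie group with identity component $\mathbf R_{>0}$. Its quotient by $\mathrm{SL}_n(K)$ is abelian, and the compact subgroups of this quotient are finite. By (C2), over a finite extension the cocycle reduces to $\mathrm{SL}_n(K)$.

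By (C4) it is then integral outside a finite set of primes of $K$. At each of these primes (C3) provides an equivariant local lattice. Together the local lattices define an equivariant $\mathcal O_K$-lattice in $K^n$. There are only countably many such lattices, so by ergodicity it lies in a single $\mathrm{SL}_n(K)$-orbit. After a change of bases it is a fixed lattice $L$. Every line $\mathbf R\tilde x$ contains a nonzero vector of $L$.

*Step* 3: *integral representatives.* We must choose one such vector equivariantly. Let $\sigma:K\to\mathbf C$ be an embedding. The point $x$ determines a complex line $\ell_x^\sigma$ in $K^n\otimes_\sigma\mathbf C$, and these lines span.

Take a quotient of this bundle which is irreducible for the cocycle. On a subprocess the lines $\ell^\sigma_x$ inject into the quotient. The quotient has reductive hull, so by (C3) we may assume that its cocycle is $\pi(g)c(g,\omega)$.

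Under the Palm measure, Lemma 1.2 shows that $\pi(H)$ preserves the image of $\ell^\sigma_{e_1}$. Being generated by unipotents, $\pi(H)$ fixes this line pointwise. A norm preserved by $c$ therefore gives an $H$-invariant norm on $\ell^\sigma_{e_1}$, and hence $G$-equivariant norms on the lines $\ell_x^\sigma$.

Do this for each $\sigma$. The nonzero vectors of $L\cap\mathbf R\tilde x$ whose norms are all at most $C$ form a finite symmetric set. For large $C$ this set is nonempty on a subprocess. Choose in it the vector $t(x)\tilde x$ with least $t(x)>0$.

The function $t$ is $G$-invariant. Pass to a subprocess on which $t$ and $1/t$ are bounded, and replace $x$ by $t(x)x$ and $E$ by $tE$. The result is a process on the same lines, it satisfies (5.2), and now $\tilde x\in L$ for all $x$.

*Step* 4: *the archimedean places.* For each archimedean place $\sigma$ of $K$, let $E_\sigma$ be the span of the $n$ functions $x\mapsto\sigma(\tilde x_i)$, over $\mathbf R$ or $\mathbf C$ as appropriate. This is a scalar family of dimension $n$, and $E_{\mathrm{id}}=E$. The spanning functions take algebraic values, so $DE_\sigma\subset E_\sigma$ for every $D\in\mathcal D$. We claim that for any function $\psi$

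$$(6.3)\qquad x_j\psi\in E_\sigma\ \ (1\le j\le N)\quad\Longrightarrow\quad\psi E\subset E_\sigma.$$

Given $\varphi\in E$, use (5.2) to find $D$ with $Dx=\varphi e_1+\rho x$ for some function $\rho$. Put $\psi'=D\psi+\rho\psi$. For $j\ge2$ we have $x_j\psi'=D(x_j\psi)\in E_\sigma$. Since $N\ge3$, Corollary 4.2(a) gives $x_1\psi'\in E_\sigma$. Therefore

$$\varphi\psi=D(x_1\psi)-x_1\psi'\in E_\sigma,$$

which proves (6.3).

Let $\mathcal A_\sigma=\{\psi\mid\psi E\subset E_\sigma\}$, and suppose it is nonzero. Its joint support is a subprocess $\Lambda'$, and a generic $\psi\in\mathcal A_\sigma$ vanishes nowhere on $\Lambda'$. There is a matrix $Y$ with

$$\psi(x)\tilde x=Y\sigma(\tilde x)\qquad(x\in\Lambda).$$

It is invertible, since the lifts of $\Lambda'$ span. Hence $\sigma$ fixes all cycle products of $\Lambda'$, and (6.2) forces $\sigma=\mathrm{id}$. When $\sigma=\mathrm{id}$, the same equation, for any $\psi\in\mathcal A_{\mathrm{id}}$, makes every $\tilde x$ an eigenvector of $Y$. By connectedness $\psi$ is then constant.

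Write $E_\sigma=\bigoplus_k\mathcal P_kC_k$ as in Theorem 4.1. By (6.3), $\mathcal P_{k-1}C_k\subset\mathcal A_\sigma$ for $k\ge1$. We conclude that $E_\sigma$ is isometric for $\sigma\ne\mathrm{id}$, and that

$$E=\operatorname{span}(x_1,\dots,x_N)\oplus C_0$$

with $C_0$ isometric.

*Step* 5: *the set $M$.* Take the functions $x_1,\dots,x_N$, an orthonormal basis of $C_0$, and orthonormal bases of the $E_\sigma$, $\sigma\ne\mathrm{id}$. Together they define $h\in\mathrm{GL}_n(K\otimes\mathbf R)$ with $hv=(\xi v,v^*)$ for $v\in L$. The map $\xi$ is equivariant and the norm $|v^*|$ is invariant. Thus

$$M=\{\xi v\mid v\in L,\ |v^*|\le r\}$$

is an equivariant set of the form (0.2). For large $r$ it contains a subprocess of the rescaled process of Step 3. □

If the orthonormal bases in Step 5 are chosen uniformly at random, the lattice $hL$ itself has a $G$-invariant law.

## 7. Proofs of the main results

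*Proof of Theorem* 0.4. Part I was proved in Section 1. Assume $\mathcal L$ is nonempty.

We first mark a point on each line $\ell\in\mathcal L$. Put $m=\min(1,\nu(\ell))$, and let $[-v,v]$ be the shortest symmetric segment of $\ell$ with mass at least $m/2$. The vectors $v$, weighted by $m$, have finite intensity by Theorem 0.1. A dilation by $m^{-1/N}$ multiplies intensity by $m$. So the unweighted vectors $\pm m^{-1/N}v$ have finite intensity. Choose the signs independently at random and pass to an ergodic component. We obtain a process $\Lambda$ whose set of lines is $\mathcal L$, and the law of $\nu$ is unchanged.

Let $\Lambda_1$ be a nonempty equivariant set of dependent points of $\Lambda$. By Theorems 2.3 and 6.1, a subprocess of $\Lambda_1$ lies in $\mathbf RM$, where $M$ is defined over a finite extension of $X$. Take the union over the fibre of this extension. We see that an equivariant subset of $\Lambda_1$ over $X$, of positive intensity, is covered by the lines of finitely many arithmetic cut-and-project sets, and that this finite collection is equivariant.

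Among countable unions of subsets covered in this way, choose one of greatest intensity. It contains every dependent point, since otherwise the argument could be applied to the dependent points it omits. Number each finite collection uniformly at random. This gives the jointly invariant sequence $M_j$.

The points on lines outside $\mathcal L_a$ are not dependent. Part II now follows from (5.1). □

*Proof of Corollary* 0.5. Under the hypothesis of (a), the set $\mathcal L\setminus\mathcal L_a$ is finite. Its law is invariant, so it is empty.

For (b), let $K_0$ be the field generated by the coefficients of the polynomial. Let $T_0\subset T$ be defined using only the derivations which vanish on $K_0$. It is equivariant and has finite codimension in $T$. As in Section 5, the term $Yx$ may almost surely be omitted from its definition.

On the points which are not dependent, $T$ satisfies no finitely supported linear relation. So the relations satisfied there by $T_0$ form a finite dimensional space. Their joint support is a finite equivariant set, and is therefore empty. The slopes of these points are thus algebraically independent over $K_0$. □

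*Proof of Corollary* 0.6. By the Mautner phenomenon $G$ is ergodic, and by Wiener's ergodic theorem the law of $\Lambda$ is a Siegel measure. If nonempty, $\Lambda$ is a process in the sense of Definition 1.1.

Repeat the construction at the start of Section 5 with the $\mathbf R^N$-valued fields $Dx+Yx+v$, $v\in\mathbf R^N$. This gives an arrangement with $\dim F_x=N$ which is equivariant under $G\ltimes\mathbf R^N$. Its rank is almost surely the transcendence degree of the coordinates.

The Palm measure for translations is $G$-invariant, and $G$ is irreducible on the dual of $\mathbf R^N$. By Lemma 1.2, any algebraic relation among the coordinates therefore produces dependent points. Theorem 2.3 then gives a subprocess of finite transcendence degree, and Theorem 6.1 applies. □

*Question* 7.1. Let $N\ge3$, and let $\Lambda$ be a process whose slopes are algebraically independent. Must its lines be those of a Poisson process?
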